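# Continuous choices of points on smooth plane curves of every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that one can continuously choose $n\ge1$ distinct points on every smooth complex plane curve of degree $d$ if and only if $d=3$ and $n\equiv 0,9,27,36,72,81$ or $99 \pmod{108}$. The choice is unique up to homotopy for $n=9,27,36$, and there are infinitely many homotopy classes for every other possible $n$. For $d\neq3$, the universal curve has no continuous section even after passing to a finite cover of the base. It follows that the Birman exact sequence does not virtually split in genus three.

## 1. Introduction

Let $U_d$ be the space of smooth curves of degree $d$ in $\mathbb{CP}^2$. An *$n$-multisection* is a continuous section of the bundle over $U_d$ whose fibre over $C$ is $\mathrm{UConf}_n(C)$, the space of $n$-element subsets of $C$. Homotopies are taken through multisections. Farb asked when multisections exist and when they are unique up to homotopy [F, Question 3.1].

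**Previous results.** For cubics, the classical examples are the 9 flexes, the 27 sextatic points, and other sets of torsion points.

- W. Chen [C] proved that an $n$-multisection can exist only if $9\mid n$.
- Banerjee and Chen [BC] excluded $n=18$ and proved uniqueness for $n=9$. Their constructions give multisections for all $n\equiv0,9,27,36,72,81,99\pmod{108}$. They found examples not homotopic to torsion constructions, the smallest having $n=216$.
- Yao [Y] excluded all $n\equiv18\pmod{36}$. Yao also proved uniqueness for $n=27$, allowing points to collide during the homotopy. This left existence open exactly for $n\equiv45,63\pmod{108}$.

For $d\ge4$, an *algebraic* multisection must satisfy $d\mid n$ [Ma]. In the continuous setting, even the case $n=1$ is stated as a conjecture in [F, Conjecture 3.2].

**New results.** We answer both continuous questions for plane curves of every degree.

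**Theorem A.** *Let $d,n\geq1$. An $n$-multisection over $U_d$ exists if and only if*
$$d=3\quad\text{and}\quad n\equiv 0,\,9,\,27,\,36,\,72,\,81\text{ or }99\pmod{108}.$$

The new content is the exclusion of both remaining residue classes for cubics, and of all $n$ for $d\ge4$. The latter follows from a stronger statement, in which the chosen points need not be distinct.

**Theorem B.** *If $d\ne3$, the pullback of the universal curve to any nonempty finite covering space of $U_d$ has no continuous section.*

**Theorem C.** *Let $d=3$. For $n=9,27,36$, every $n$-multisection is homotopic to the flexes, the sextatic points, or their union, respectively. For every other $n$ allowed by Theorem A there are infinitely many homotopy classes.*

In particular, the least degree of a multisection not homotopic to a torsion construction is 72.

L. Chen and Salter [CS] proved that the Birman exact sequence does not virtually split in genus at least four. Our argument for quartics gives genus three.

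**Corollary D.** *The sequence $1\to\pi_1(\Sigma_3)\to\mathrm{Mod}(\Sigma_3,*)\to\mathrm{Mod}(\Sigma_3)\to1$ does not split over any subgroup of finite index.*

Section 2 treats cubics. It develops the lifting argument of [C] and, like [Y], separates points according to the action of $-I$. Sections 3–5 treat $d\ge4$ and are independent of Section 2. Their use of centralizers and point-pushing subgroups is inspired by [CS]. Proposition 3.2 is a homological analogue, in genus one, of the results of Earle and Kra on holomorphic sections [EK].

**Conventions.** A *cocycle* satisfies $u(ab)=u(a)+a\,u(b)$. The coboundary of $v$ is $\delta v(a)=v-av$. We write $\mathbb T=\mathbb R^2/\mathbb Z^2$. Standard facts about mapping class groups can be found in [FM].

## 2. Cubics

### 2.1. The set of branches

Let $\mathbb H$ be the upper half-plane, viewed as the space of positively oriented linear complex structures on $\mathbb R^2$. Let $\mathcal F$ be the space of pairs $(J,j)$, where $J\in\mathbb H$ and $j:(\mathbb T,J)\to\mathbb{CP}^2$ is a holomorphic embedding onto a cubic with $j(0)$ a flex. This is a principal $\mathrm{PGL}_3(\mathbb C)$-bundle over $\mathbb H$. Hence $\mathcal F$ is connected and $\pi_1(\mathcal F)=\mathbb Z/3$.

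Put
$$\Lambda=\tfrac13\mathbb Z^2,\qquad E=\Lambda\rtimes \mathrm{SL}_2(\mathbb Z),\qquad \bar E=E/\mathbb Z^2 .$$
The group $E$ acts affinely on $\mathbb R^2$, and $\bar E$ acts on $\mathbb T$. An element $g$ with linear part $A$ acts on $\mathcal F$ by $g(J,j)=(AJA^{-1},j\circ g^{-1})$.

The flexes of $j(\mathbb T)$ are $j(\Lambda/\mathbb Z^2)$, and isomorphisms of complex tori are affine. So $\mathcal F\to U_3$ is a regular covering with group $\bar E$. An $n$-multisection is therefore the same as an $\bar E$-equivariant map
$$S:\mathcal F\to \mathrm{UConf}_n(\mathbb T).$$

The target is an aspherical manifold [FN], so its fundamental group is torsion-free. Thus $S$ is trivial on $\pi_1$. Its $n$ points can therefore be labelled continuously, and each labelled point lifts to $\mathbb R^2$. Define
$$X=\{x:\mathcal F\to\mathbb R^2\text{ continuous}\ :\ x(\varphi)\bmod\mathbb Z^2\in S(\varphi)\text{ for all }\varphi\}.$$
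Distinct elements of $X$ are nowhere equal. The group $E$ acts on $X$ by $(gx)(\varphi)=g(x(g^{-1}\varphi))$.

The subgroup $\mathbb Z^2$ acts freely on $X$ with $n$ orbits. Since $3\Lambda=\mathbb Z^2$, the group $\Lambda$ also acts freely. Hence
$$Q=X/\Lambda$$
is an $\mathrm{SL}_2(\mathbb Z)$-set with $m=n/9$ elements. This recovers Chen's theorem. The same construction over $\mathcal F\times[0,1]$ shows that the isomorphism class of the $E$-set $X$ is a homotopy invariant.

### 2.2. The obstruction

**Lemma 2.1.** *Let $A\in\mathrm{SL}_2(\mathbb Z)$ have finite order, with $A\ne I$. There is an injection $Q^A\to\Lambda/(I-A)\Lambda$ that is equivariant for the centralizer of $A$.*

*Proof.* Any $g=(v,A)\in E$ has finite order. We first show that $g$ fixes at most one element of $X$.

Identify $\mathbb R^2$ with $\mathbb C$ so that $A$ is multiplication by $\omega\neq1$. If $g$ fixes $x\neq y$, then $f=x-y:\mathcal F\to\mathbb C^\times$ satisfies $f(g\varphi)=\omega f(\varphi)$. Since $\pi_1(\mathcal F)$ is finite, $f$ has a continuous logarithm. The difference $\log f(g\varphi)-\log f(\varphi)$ is a constant $c$ with $e^c=\omega$. Summing over an orbit of $g$ gives $c=0$, a contradiction.

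Now let $q\in Q^A$ and choose $x\in X$ above $q$. There is a unique $v\in\Lambda$ such that $(v,A)$ fixes $x$. Acting on $x$ by $\lambda\in\Lambda$ changes $v$ by $(I-A)\lambda$. So $q\mapsto[v]$ is well defined, and it is injective by the preceding paragraph. If $A'$ commutes with $A$, then $(0,A')x$ is fixed by $(A'v,A)$, which proves equivariance. ∎

Write $Q=Q_0\sqcup Q_1$, where $Q_0$ is the fixed set of $-I$. Both parts are $\mathrm{SL}_2(\mathbb Z)$-invariant.

- By Lemma 2.1, $Q_0$ embeds as an invariant subset of $\Lambda/2\Lambda$. The orbits there have sizes 1 and 3.
- An element of order 4 has square $-I$, so it acts freely on $Q_1$. Thus 4 divides $|Q_1|$.
- If $A$ has order 3, then $\det(I-A)=3$, so $|Q_1^A|\le3$. Since $-I$ acts freely on $Q_1^A$, this set has 0 or 2 elements. Thus $|Q_1|\equiv0$ or $2\pmod 3$.

We conclude that
$$m=m_0+m_1,\qquad m_0=|Q_0|\in\{0,1,3,4\},\qquad m_1=|Q_1|\equiv0\text{ or }8\pmod{12}.\tag{1}$$
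Hence $m\equiv0,1,3,4,8,9$ or $11\pmod{12}$. This is the necessity statement of Theorem A for $d=3$.

### 2.3. Existence and infinitely many homotopy classes

Let $m_0\in\{0,1,3,4\}$ and $0\le m_1\equiv0,8\pmod{12}$, with $m=m_0+m_1>0$. Put $\mathbb T'=\mathbb R^2/\Lambda$.

The plane $\mathbb H$ retracts equivariantly onto the standard tree of $\mathrm{SL}_2(\mathbb Z)=C_4*_{C_2}C_6$. Identify a fundamental edge with $[0,1]$. An equivariant map from this tree to $\mathrm{UConf}_m(\mathbb T')$ is the same as a path $S_t$ of $(-I)$-invariant configurations, with $S_0$ invariant under $C_4$ and $S_1$ invariant under $C_6$. Composing with the map from $\mathcal F$ to the tree, and taking preimages under $\mathbb T\to\mathbb T'$, gives a $9m$-multisection.

To construct such a path, keep fixed an $\mathrm{SL}_2(\mathbb Z)$-invariant set of $m_0$ two-torsion points. At $t=0$, add $m_1/4$ free $C_4$-orbits. At $t=1$, add $\lfloor m_1/6\rfloor$ free $C_6$-orbits and, if $m_1\equiv8\pmod{12}$, the two nonzero fixed points of $C_3$. The two added sets can be joined through $(-I)$-invariant sets, because
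$$\mathrm{UConf}_{m_1/2}\big((\mathbb T'\smallsetminus\mathbb T'[2])/{\pm1}\big)$$
is connected. This recovers the existence statement of Theorem A.

For every allowed $m\notin\{1,3,4\}$ we can take $m_1>0$. We show that infinitely many homotopy classes then occur.

Let $W=(\mathbb R^2)^Q$, with the action $(Aw)_{Aq}=Aw_q$. Choose a representative in $X$ of each $q\in Q$. Together these representatives give a map $\mathbf x$ from the tree to $W$. The expression
$$z(A)=A\,\mathbf x(A^{-1}t)-\mathbf x(t)$$
is independent of $t$, and defines the cocycle describing the action of $\mathrm{SL}_2(\mathbb Z)$ on the representatives. The $E$-set $X$ determines $[z]\in H^1(\mathrm{SL}_2(\mathbb Z);W)$ up to the finite group $\mathrm{Aut}(Q)$.

We have $z=-\delta\mathbf x(0)$ on $C_4$ and $z=-\delta\mathbf x(1)$ on $C_6$. Consequently $[z]$ determines
$$\mathbf x(1)-\mathbf x(0)\quad\text{modulo}\quad W^{C_4}+W^{C_6}.\tag{2}$$
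A free orbit in $Q$ contributes 2 to the dimension of an invariant subspace, and a non-free orbit contributes 0. Therefore
$$\dim(W^{C_4}+W^{C_6})\le m_1/2+m_1/3<m_1.$$

Now append to $S_t$ a loop of the $m_1/2$ added pairs $\pm y_i$, in which every $y_i$ returns to its own position. The homology classes of the loops traced by the $y_i$ can be prescribed arbitrarily, since the forbidden conditions $y_i=\pm y_j$ and $y_i\in\mathbb T'[2]$ have real codimension two. This leaves the $\mathrm{SL}_2(\mathbb Z)$-set $Q$ unchanged. It changes $\mathbf x(1)-\mathbf x(0)$ by an arbitrary element of a lattice of rank $m_1$. So (2) takes infinitely many values, which proves the second assertion of Theorem C.

### 2.4. Uniqueness

Let $S$ be a multisection with $m\in\{1,3,4\}$. By (1), $Q=Q_0$.

Let $\widetilde C$ be the universal cover of $\mathrm{UConf}_n(\mathbb T)$, and lift $S$ to $\widetilde S:\mathcal F\to\widetilde C$. The action of $\bar E$ lifts uniquely to an action on $\widetilde C$ for which $\widetilde S$ is equivariant. We claim that the finite normal subgroup
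$$\Phi=(\Lambda/\mathbb Z^2)\rtimes\{\pm I\}\subset\bar E$$
has exactly one fixed point in $\widetilde C$.

A point of $\widetilde C$ gives a configuration labelled by $X/\mathbb Z^2$. Since $Q=Q_0$, each label is fixed by an element of $\Phi$ with linear part $-I$. So a fixed point of $\Phi$ gives a configuration contained in $\mathbb T[6]$. In particular, $\widetilde C^\Phi$ is countable.

Translations define a free action of $\mathbb R^2$ on $\widetilde C$. Let $Z$ be the quotient. Then $\mathbb H\times Z$ is the Teichmüller space of a torus with $n$ marked points. The group $\Phi$ acts on it by mapping classes, and acts trivially on the factor $\mathbb H$. Its fixed set is nonempty by Nielsen realization [K], and path connected by uniqueness of Teichmüller geodesics. Thus $Z^\Phi$ is nonempty and path connected.

Over each point of $Z^\Phi$, the finite group $\Phi$ acts affinely on the $\mathbb R^2$-orbit. It has a unique fixed point there, because $-I$ occurs as a linear part. Hence $\widetilde C^\Phi\to Z^\Phi$ is a bijection. A nonempty countable path-connected subset of a manifold is a point, and the claim follows.

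By normality, $\bar E$ fixes this point. Since $\widetilde C$ is contractible and $\mathcal F\to U_3$ is a principal $\bar E$-bundle, $\widetilde S$ is equivariantly homotopic to the constant map at this point. So $S$ is homotopic to a constant $\bar E$-invariant subset of $\mathbb T[6]$. The two orbits in $\mathbb T[6]$ are the flexes and the sextatic points. This completes the proof of Theorem C. ∎

## 3. Adding a third point on a torus

### 3.1. Notation

Write $T_c$ for the right Dehn twist about $c$. We choose the sign of the intersection form so that $T_c(v)=v+\langle c,v\rangle c$. In Birman exact sequences, we identify the fundamental group with the point-pushing subgroup so that $f\gamma f^{-1}=f_*(\gamma)$.

A *chain* is a triple $(c_1,c_2,c_3)$ of oriented simple closed curves such that $c_1\cap c_3=\emptyset$ and $c_2$ meets each of $c_1,c_3$ transversally once. Let $B=B_4$ be the braid group with standard generators $\sigma_1,\sigma_2,\sigma_3$, acting by $\sigma_i\mapsto T_{c_i}$. Its central element $\Delta=(\sigma_1\sigma_2\sigma_3)^4$ acts as the product of the two boundary twists of a neighbourhood of the chain.

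For $h\in\mathbb Q^3$, the affine maps $v\mapsto T_{c_i}v+h_ic_i$ of rational homology satisfy the relations of $B$. Indeed, the first and third commute, and each adjacent pair has a common fixed point. So there is a cocycle $u_h$ on $B$, linear in $h$, with
$$u_h(\sigma_i)=h_ic_i.$$
Note that $u_h(\sigma_i^N)=Nh_ic_i$, and that $\delta v=u_h$ for $h_i=-\langle c_i,v\rangle$.

Call $h$ *admissible* if
$$h\in\mathbb Z^3,\qquad\text{or}\qquad h\in(\tfrac12\mathbb Z)^3\ \text{ and }\ h_1-h_3\notin\mathbb Z .$$
This condition is invariant under translation by $\mathbb Z^3$ and under reorientation of the curves.

Let $o=0$, $p$ and $x$ be distinct points of $\mathbb T$, with lifts $\tilde o=0,\tilde p,\tilde x$. For a mapping class $f$ fixing marked points $q,q'$, let $A_f\in\mathrm{SL}_2(\mathbb Z)$ be its action on homology. Put
$$\kappa_{qq'}(f)=\tilde q'-\tilde f(\tilde q')\in\mathbb Z^2,$$
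where $\tilde f$ is the lift of $f$ fixing $\tilde q$. These functions are cocycles, and
$$\kappa_{ox}=\kappa_{op}+\kappa_{px},\qquad \kappa_{qq'}(T_c)\in\mathbb Zc .$$

Let $P=\mathrm{PMod}(\mathbb T;o,p)$ and $\kappa=\kappa_{op}$. The kernel of $P\to\mathrm{SL}_2(\mathbb Z)$ is $F=\pi_1(\mathbb T\smallsetminus o,p)$, and $\kappa|_F$ is the abelianization map.

Take a chain in $\mathbb T$ such that $c_1,c_3$ are parallel and separate $o$ from $p$. It defines a surjection $\theta:B\to P$ with $\theta(\Delta)=1$. Since $\theta(\sigma_1\sigma_3^{-1})$ pushes $p$ once around a loop parallel to $c_1$,
$$\kappa\theta=u_k\quad\text{for some }k\in\mathbb Z^3\text{ with }k_1-k_3=\pm1.\tag{3}$$

The map $B\to\mathrm{SL}_2(\mathbb Z)$ factors through the quotient $B_3$ obtained by setting $\sigma_1=\sigma_3$. The kernel of $B_3\to\mathrm{SL}_2(\mathbb Z)$ is generated by the image of $\Delta$. So $\theta$ maps $\ker(B\to B_3)$ onto $F$. This kernel is free of rank two [G], and free groups of finite rank are Hopfian, so the map is an isomorphism. We use it to regard $F$ also as a normal subgroup of $B$.

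### 3.2. An integrality lemma

**Lemma 3.1.** *Let $B'\le B$ have finite index and put $F'=F\cap B'$. Let $\psi:B'\to P$ be a homomorphism with $A_{\psi(b)}=A_{\theta(b)}$ for all $b$. Then $\kappa\psi=r\,\kappa\theta$ on $F'$ for some real number $r$. If $r\ne0$, then $1/r\in\mathbb Z$, and there is $v\in\mathbb Z^2$ such that*
$$\kappa\psi=r(\kappa\theta+\delta v)\quad\text{on }B'.$$

*Proof.* Write $A_b=A_{\theta(b)}$, and note that $\psi(F')\subset F$. Call an element of $F$ *peripheral* if it is conjugate to a nonzero power of a loop around $o$.

*Step 1: peripheral elements.* Let $z\in F'$ be peripheral, and let $C_z$ be its centralizer in $B'$. Every $B$-conjugate of $z$ is an $F$-conjugate of $z$. Thus $B$ is the product of $F$ and the centralizer of $z$ in $B$. It follows that $F'C_z$ has finite index in $B'$.

In particular, $A_b$ is hyperbolic for some $b\in C_z$. Since $\psi(b)$ commutes with $\psi(z)$, the conjugacy class of $\psi(z)$ is fixed by a pseudo-Anosov map of $\mathbb T\smallsetminus o$. Hence $\psi(z)$ is trivial or peripheral.

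*Step 2: the number $r$.* Take the cover of $\mathbb T\smallsetminus o$ corresponding to $F'$ and fill in its punctures. This gives a closed translation surface $\bar S$. By Step 1, $\kappa\psi|_{F'}$ defines a class in $H^1(\bar S;\mathbb R^2)$. The class defined by $\kappa\theta|_{F'}$ is $(dx,dy)$. Both homomorphisms are equivariant for conjugation by $B'$.

Choose $b\in B'$ such that $A_b$ has eigenvalues $\lambda>1$ and $\lambda^{-1}$. Choose nonzero linear forms $\ell_\pm$ with $\ell_\pm A_b=\lambda^{\pm1}\ell_\pm$. Since $b$ normalizes $F'$, the linear map $A_b$ lifts to an affine map $f$ of $\bar S$ inducing conjugation by $b$ on $H_1(\bar S)$.

The $\lambda$-eigenspace of $f^*$ is spanned by $[d\ell_+]$. This is known [Mc, §5], and we include a proof. Represent an eigenclass by a closed form $a_+d\ell_++a_-d\ell_-$ that vanishes near the filled-in points. The same class is represented by
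$$(a_+\circ f^k)\,d\ell_++\lambda^{-2k}(a_-\circ f^k)\,d\ell_-\qquad(k\ge0).$$
The (pseudo-)Anosov map $f$ is ergodic for area. So the Cesàro averages of these forms converge in $L^2$ to a constant multiple of $d\ell_+$. Pairing with closed forms proves the assertion. The same argument for $f^{-1}$ treats the eigenvalue $\lambda^{-1}$.

Thus $\ell_\pm\kappa\psi$ is proportional to $\ell_\pm\kappa\theta$ on $F'$. Equivalently, $\kappa\psi=D\,\kappa\theta$ on $F'$ for a real matrix $D$. By equivariance, $D$ commutes with a finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$, so $D=rI$. Assume from now on that $r\ne0$.

*Step 3: positions of peripheral elements.* A peripheral element $z\in F$ lifts to a loop in $\mathbb R^2\smallsetminus\mathbb Z^2$ based at $\tilde p$. This loop is freely homotopic to a power of a small circle around a unique lattice point $e(z)$. The definition of $\kappa$ gives
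$$e(fzf^{-1})=A_fe(z)+\kappa(f)\qquad(f\in P).\tag{4}$$

Let $\mathcal Z$ be the set of peripheral $z\in F'$ with $\psi(z)\ne1$. For $z\in\mathcal Z$, equation (4) shows that $\kappa\theta=\delta e(z)$ and $\kappa\psi=\delta e(\psi z)$ on $C_z$. So the cocycle
$$\eta=\kappa\psi-r\kappa\theta-\delta\big(e(\psi z)-re(z)\big)$$
vanishes on the finite-index subgroup $F'C_z$.

If a cocycle vanishes on a normal subgroup, all its values are fixed by that subgroup. A finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$ fixes no nonzero vector. Hence $\eta=0$ on $B'$. For the same reason, a coboundary $\delta w$ on $B'$ determines $w$. So, provided $\mathcal Z\neq\emptyset$, there is a single $w\in\mathbb R^2$ with
$$\kappa\psi=r\kappa\theta+\delta w,\qquad e(\psi z)=re(z)+w\quad\text{for all }z\in\mathcal Z.\tag{5}$$

*Step 4: every lattice point has the form $e(\psi z)$ with $z\in\mathcal Z$.* The group $L=\kappa\psi(F')$ has finite index in $\mathbb Z^2$. By (4), the set of points $e(\psi z)$ is $L$-invariant. Suppose that it misses a coset $e_0+L$. Then the homomorphism
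$$F'\xrightarrow{\ \psi\ }\pi_1\big((\mathbb R^2\smallsetminus\mathbb Z^2)/L\big)\longrightarrow\pi_1\big((\mathbb R^2\smallsetminus(e_0+L))/L\big)$$
kills all peripheral elements, so it factors through $\pi_1(\bar S)$. It is therefore induced by a map $\bar S\to\mathbb R^2/L$ that misses a point, and this map has degree zero.

On the other hand, this map pulls $[dx],[dy]$ back to $r[dx],r[dy]$. The pullback of $dx\wedge dy$ thus has integral $r^2\,\mathrm{area}(\bar S)\neq0$, a contradiction.

Step 4 and (5) give $\mathbb Z^2\subset r\mathbb Z^2+w$. Therefore $w=rv$ with $v\in\mathbb Z^2$, and $1/r\in\mathbb Z$. ∎

**Proposition 3.2.** *Let $B'\le B$ have finite index, and let $s:B'\to\mathrm{PMod}(\mathbb T;o,p,x)$ be a homomorphism lifting $\theta$. Then $\kappa_{ox}s=u_h$ on $B'$ for an admissible $h$.*

*Proof.* Identify each of $(\mathbb T;o,x)$ and $(\mathbb T;p,x)$ with $(\mathbb T;o,p)$, using a homeomorphism isotopic to the identity that matches the chosen lifts. Forgetting $p$, respectively $o$, then gives two homomorphisms $B'\to P$ as in Lemma 3.1. Their cocycles are $\kappa_{ox}s$ and $\kappa_{px}s=\kappa_{ox}s-\kappa\theta$. So their associated numbers are $r$ and $r-1$ for some $r$.

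If $r=1$, the lemma gives $\kappa_{ox}s=\kappa\theta+\delta v$ with $v\in\mathbb Z^2$. If $r=0$, applying it to the second homomorphism gives $\kappa_{ox}s=-\delta v$ with $v\in\mathbb Z^2$. In both cases we obtain $h\in\mathbb Z^3$.

Otherwise $1/r$ and $1/(r-1)$ are both integers, which forces $r=\frac12$. Then $\kappa_{ox}s=\frac12(\kappa\theta+\delta v)$ with $v\in\mathbb Z^2$. Since $c_1$ and $c_3$ are homologous in $\mathbb T$, equation (3) shows that this is $u_h$ with $h\in(\frac12\mathbb Z)^3$ and $h_1-h_3=\pm\frac12$. ∎

## 4. Chains in a closed surface

Let $\Sigma$ be a closed oriented surface of genus $g\ge3$, and put
$$\pi=\pi_1(\Sigma,*),\qquad M=\mathrm{Mod}(\Sigma,*),\qquad H=H_1(\Sigma;\mathbb Q).$$
Let $(c_1,c_2,c_3)$ be a chain missing $*$, with $c_1,c_3$ linearly independent in $H$. Define $\tau:B\to M$ by $\tau(\sigma_i)=T_{c_i}$. Let $V^\perp\subset H$ be the subspace orthogonal to all three curves. The group $B$ acts trivially on $V^\perp$, and none of the $c_i$ lies in it.

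**Proposition 4.1.** *Let $B'\le B$ have finite index. Let $s:B'\to M$ be a homomorphism of the form $s(b)=\gamma_b\tau(b)$ with $\gamma_b\in\pi$. Then there is an admissible $h$ such that*
$$[\gamma_b]\equiv u_h(b)\pmod{V^\perp}\qquad\text{for all }b\in B'.$$

*Proof.* Let $Y$ be a regular neighbourhood of the chain, enlarged by an isotopy to contain $*$ in its interior. It is a torus with two boundary components. These are homologous to $\pm c_1\pm c_3\neq0$. So the complementary surface $R$ is connected, of genus $g-2\ge1$.

Let $\mathcal T$ be the Bass–Serre tree of the decomposition $\Sigma=Y\cup R$. Its vertices are the components of the preimages of $Y$ and $R$ in the universal cover. The group $\pi\rtimes B$ acts on $\mathcal T$, preserving the two types of vertices. Here $\pi$ acts by deck transformations. An element $b\in B$ acts by the lift, fixing the base point $\tilde *$, of a representative $f_b$ of $\tau(b)$ supported in $Y$. Let $B'$ act through the homomorphism $b\mapsto(\gamma_b,b)$.

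*Step 1: $B'$ fixes a vertex.* Choose $N>0$ with $\Delta^N\in B'$, and let $\zeta$ be the automorphism of $\mathcal T$ by which $\Delta^N$ acts. It commutes with $B'$. It is induced by a lift of the $N$th power of the multitwist about $\partial Y$.

Suppose first that $\zeta$ is hyperbolic, so that $B'$ preserves its axis. At each $Y$-vertex of the axis, the two edges of the axis determine an essential homotopy class of paths in $Y$, with endpoints free on $\partial Y$. Only finitely many classes arise, because $\zeta$ acts cocompactly on the axis and boundary twists fix every such class. So $B'$ permutes a nonempty finite set of essential path classes. But $B'$ contains an element that is pseudo-Anosov on $Y$, and such an element has no periodic essential path class. This is a contradiction.

Thus the fixed tree of $\zeta$ is nonempty. On the component corresponding to a fixed vertex $y$, and away from the twisting annuli, the lifted multitwist agrees with a deck transformation $\beta_y$ stabilizing that component. If $\zeta$ fixes two edges at $y$, then $\beta_y$ preserves two distinct boundary lines. This forces $\beta_y=1$, since $Y$ and $R$ have negative Euler characteristic.

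For adjacent fixed vertices $y,y'$, the elements $\beta_y,\beta_{y'}$ differ by the $N$th power of a generator of the edge group. They cannot both be trivial. So the fixed tree has diameter at most two. The group $B'$ preserves its centre and the vertex types, and hence fixes a vertex.

*Step 2: the fixed vertex has type $R$.* Let $\eta$ be the projection to $\Sigma$ of a path from $\tilde *$ to the corresponding component. Put $\beta_b=\eta\cdot\overline{f_b(\eta)}\in\pi$. Then $(\beta_b,b)$ fixes the vertex for every $b\in B$.

The function $b\mapsto[\beta_b]$ is a cocycle with $[\beta_{\sigma_i}]\in\mathbb Zc_i$. So it equals $u_h$ for some $h\in\mathbb Z^3$. For $b\in B'$, the element $\gamma_b\beta_b^{-1}$ stabilizes the vertex. Its homology class comes from $H_1(R)$ and therefore lies in $V^\perp$, as required.

*Step 3: the fixed vertex has type $Y$.* Conjugating $s$ by an element of $\pi$ changes $[\gamma_b]$ by an integral coboundary, which does not affect the conclusion. So we may assume that the fixed component contains $\tilde *$. Then $\gamma_b\in\pi_1(Y,*)$ for all $b\in B'$.

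Cap $\partial Y$ with two discs marked by $o$ and $p$, and put $x=*$. Performing the same point pushes and twists on the resulting torus gives homomorphisms
$$\bar\tau:B\to\mathrm{PMod}(\mathbb T;o,p,x),\qquad \bar s(b)=\gamma_b\bar\tau(b)\quad(b\in B'),$$
both lifting $\theta$. In $H_1(\mathbb T)$ we have
$$[\gamma_b]=\kappa_{ox}\bar s(b)-\kappa_{ox}\bar\tau(b).$$
The last cocycle is $u_k$ with $k\in\mathbb Z^3$. By Proposition 3.2, $[\gamma_b]=u_h(b)$ in $H_1(\mathbb T;\mathbb Q)$ for an admissible $h$.

Both sides are defined in $H_1(Y;\mathbb Q)$. There they differ by a multiple of a boundary class, and the boundary classes map into $V^\perp$. ∎

## 5. Curves of degree at least four

Fix $d\ge4$. Take the Fermat curve $\Sigma$ as base point of $U_d$; it has genus $\binom{d-1}{2}\ge3$. Put $G=\pi_1(U_d)$, and let $\rho:G\to\mathrm{Mod}(\Sigma)$ be the monodromy. We keep the notation $\pi,M,H$ of Section 4.

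**Theorem 5.1.** *The restriction of $\rho$ to a finite-index subgroup of $G$ never lifts to $M$.*

We will show that such a lift forces a lift of all of $\rho$ to $M/[\pi,\pi]$. We begin by ruling out the latter.

### 5.1. Elements of finite order

Every projective automorphism $\alpha$ of $\Sigma$ is the monodromy of a finite-order element of $G$. Indeed, lift $\alpha$ to a finite-order matrix $\tilde\alpha$ in the simply connected group $\mathrm{SL}_3(\mathbb C)$. The orbit map $\mathrm{SL}_3(\mathbb C)/\langle\tilde\alpha\rangle\to U_d$ gives a homomorphism $\langle\tilde\alpha\rangle\to G$ with monodromy image $\langle\alpha\rangle$. This construction is used for cubics in [DL].

Let $\omega=e^{2\pi i/d}$. The quotient of $\Sigma$ by $\mathrm{diag}(1,1,\omega)$ is a sphere. Hence $G$ fixes no nonzero vector of $H$.

**Lemma 5.2.** *The homomorphism $\rho$ does not lift to $M/[\pi,\pi]$.*

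*Proof.* The automorphism $\alpha=\mathrm{diag}(1,\omega,\omega^2)$ has order $d$. Every point of $\Sigma$ has at least two nonzero coordinates, so its stabilizer in $\langle\alpha\rangle$ has order at most two.

The preimage $\Pi\subset M$ of $\langle\alpha\rangle$ is the orbifold fundamental group of $\Sigma/\langle\alpha\rangle$. All cone points have order two. The standard presentation of $\Pi$ therefore shows that the torsion of $\Pi^{\mathrm{ab}}$ is killed by 2.

A lift of $\rho$ would give a finite-order element of $\Pi/[\pi,\pi]$ above $\alpha$. Its image in $\Pi^{\mathrm{ab}}$ would have order at most two and would map to $\alpha$. This is impossible since $d>2$. ∎

### 5.2. Vanishing cycles

Let $\Gamma$ be the graph with vertex set $\{1,\dots,d-1\}^2$ in which two vertices are adjacent when their difference is $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$. We use the following part of Lönne's presentation [L]. See [S, §5] for this formulation and for the monodromy of the generators.

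> **Theorem (Lönne).** The group $G$ has generators $t_i$ indexed by the vertices of $\Gamma$. They satisfy $t_it_jt_i=t_jt_it_j$ for adjacent vertices and $t_it_j=t_jt_i$ otherwise. Each $\rho(t_i)$ is a right Dehn twist about a vanishing cycle $c_i$.

Since $G$ has no invariant vectors in $H$, the classes $c_i$ span $H$. The $t_i$ are mutually conjugate, so all the $c_i$ are nonseparating.

**Lemma 5.3.** *The geometric intersection number of $c_i$ and $c_j$ is 1 for adjacent vertices and 0 otherwise. For $i\ne j$, the classes $c_i,c_j$ are linearly independent. Every edge of $\Gamma$ lies in an induced path with three vertices.*

*Proof.* Commuting twists have disjoint curves. Distinct twists satisfying the braid relation have curves meeting once [FM, Chapter 3]. For the first assertion it remains to exclude $\rho(t_i)=\rho(t_j)$ with $i,j$ adjacent.

Suppose this happens, and let $I_0=\{k:\rho(t_k)=\rho(t_i)\}$. Two group elements that both commute and satisfy the braid relation are equal. So a vertex outside $I_0$ is adjacent either to all of $I_0$ or to none of it.

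The vertices $i,j$ have at most two common neighbours, and these are not adjacent to each other. Removing them leaves $\Gamma$ connected, because the neighbours of any vertex span a connected subgraph. So $I_0$ contains all the remaining vertices, of which there are at least seven. Valences are at most six, so the removed vertices also lie in $I_0$. Thus all the twists coincide, which contradicts the fact that the $c_k$ span $H$.

Next we claim that for $i\neq j$, some third vertex is adjacent to exactly one of them. Two vertices have at most two common neighbours. If the claim fails, both $i$ and $j$ have valence at most three, so they are corners of the grid. Corners are nonadjacent since $d\ge4$, so both have valence two. They are then $(1,1)$ and $(d-1,d-1)$, which have different neighbours. This proves the claim, and the last two assertions follow from it. ∎

Put the curves $c_i$ in pairwise minimal position and choose $*$ off them. The twists $T_i=T_{c_i}\in M$ satisfy the same braid and commutation relations as the $t_i$. Every induced path with three vertices gives a chain satisfying the hypotheses of Section 4, together with a homomorphism $B\to G$.

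### 5.3. Proof of Theorem 5.1

Suppose that $\rho$ lifts to $M$ on a finite-index subgroup $G'$. We may assume that $G'$ is normal. Put $N=[G:G']$, and let $\mathcal S\neq\emptyset$ be the set of all homomorphisms $G'\to M$ lifting $\rho$.

The group
$$\widehat G=\{(a,f)\in G\times M: f\text{ lifts }\rho(a)\}$$
is an extension of $G$ by $\pi$. It acts on $\mathcal S$ by
$$((a,f)s)(b)=f\,s(a^{-1}ba)\,f^{-1}.$$
Put $\hat t_i=(t_i,T_i)$. For $s\in\mathcal S$, define
$$w_i(s)=\tfrac1N\big[s(t_i^N)\,T_i^{-N}\big]\in H.$$
For an induced path $(i,j,k)$, apply Proposition 4.1 to the preimage of $G'$ in $B$. It gives an admissible triple $(h_i,h_j,h_k)$, a priori depending on the path, such that
$$w_l(s)\equiv h_lc_l\pmod{V^\perp}\qquad(l=i,j,k).\tag{6}$$

**Claim 1.** *For every vertex $i$ and every $s\in\mathcal S$, we have $w_i(s)\in\mathbb Zc_i$.*

Fix $s$ and write $w_i=w_i(s)$. First consider the vertex $v=(2,2)$, whose neighbours span a hexagon. Apply (6) to $(a,v,b)$ for each pair $a,b$ of nonadjacent neighbours of $v$. We obtain $\langle c_v,w_v\rangle=0$ and
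$$h_v=\frac{\langle c_a,w_v\rangle}{\langle c_a,c_v\rangle}=\frac{\langle c_b,w_v\rangle}{\langle c_b,c_v\rangle},\qquad h_a=\frac{\langle c_v,w_a\rangle}{\langle c_v,c_a\rangle}.$$
The complement graph of a hexagon is connected, so $h_v$ is independent of the pair $a,b$. The second formula shows that $h_a$ is independent of $b$.

Choose three pairwise nonadjacent neighbours of $v$. Their three numbers $h_a$ lie in $\frac12\mathbb Z$, so two of them are congruent modulo $\mathbb Z$. Admissibility for this pair forces $h_v\in\mathbb Z$.

The vector $w_v-h_vc_v$ is orthogonal to $c_v$ and to the curves of all neighbours of $v$. If $j\ne v$ is not a neighbour, then $s(t_j^N)$ and $s(t_v^N)$ commute. This gives $w_v+T_v^Nw_j=w_j+T_j^Nw_v$, that is,
$$\langle c_v,w_j\rangle c_v=\langle c_j,w_v\rangle c_j.$$
By Lemma 5.3, $\langle c_j,w_v\rangle=0$. So $w_v-h_vc_v$ is orthogonal to every $c_j$, and hence is zero. This proves the claim for $v$ and all $s$.

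Every $\hat t_i$ is conjugate to $\hat t_v$ by some $(a,f)\in\widehat G$. Then $fc_v=\pm c_i$ and $w_i((a,f)s)=fw_v(s)$. This proves Claim 1 for all $i$.

We can now write $w_i(s)=h_i(s)c_i$ with $h_i(s)\in\mathbb Z$. Every triple in (6) consists of these integers.

**Claim 2.** *For all vertices $i,j$, all $s\in\mathcal S$ and all $\gamma\in\pi$,*
$$h_j(\gamma s)=h_j(s)-\langle c_j,[\gamma]\rangle,\qquad h_j(\hat t_is)=h_j(s)+h_i(s)\langle c_j,c_i\rangle.\tag{7}$$

Conjugation by $\gamma$ changes $Nw_j$ by $[\gamma]-T_j^N[\gamma]$, which gives the first formula. If $i,j$ are equal or nonadjacent, then $w_j(\hat t_is)=T_iw_j(s)=w_j(s)$, which gives the second.

Suppose that $i,j$ are adjacent. Choose an induced three-vertex path containing them, and let $\sigma,\sigma'\in B$ be the generators corresponding to $i,j$. The preimage $B'$ of $G'$ is normal in $B$. By Proposition 4.1, the cocycle of $s$ on $B'$ is $u_h$ modulo $V^\perp$. So the cocycle of $\hat t_is$ is, modulo $V^\perp$,
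$$b\longmapsto\sigma\,u_h(\sigma^{-1}b\sigma)=u_h(b)+(b-1)u_h(\sigma).$$
At $b=\sigma'^N$ this equals $N\big(h_j(s)+h_i(s)\langle c_j,c_i\rangle\big)c_j$. Since $c_j\notin V^\perp$, Claim 2 follows.

**Conclusion.** Fix $s_0\in\mathcal S$. By Claim 1, we can choose $\gamma_i\in\pi$ with $[\gamma_i]=h_i(s_0)c_i$. By (7),
$$h_j(\gamma_i\hat t_is)=h_j(s)+\big(h_i(s)-h_i(s_0)\big)\langle c_j,c_i\rangle .$$
Thus $\gamma_i\hat t_i$ transforms the vector $(h_j(s))_j$ by an invertible affine map fixing $(h_j(s_0))_j$. The subgroup $K\le\widehat G$ generated by the elements $\gamma_i\hat t_i$ therefore preserves the set
$$\{s\in\mathcal S: h_j(s)=h_j(s_0)\text{ for all }j\}.$$

If $\gamma\in K\cap\pi$, then (7) gives $\langle c_j,[\gamma]\rangle=0$ for all $j$, so $\gamma\in[\pi,\pi]$. Also, $K$ surjects onto $G$. Hence the projection $K\to M$ induces a lift
$$G=K/(K\cap\pi)\longrightarrow M/[\pi,\pi]$$
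of $\rho$. This contradicts Lemma 5.2 and proves Theorem 5.1. ∎

## 6. Completion of the proofs

**Proof of Theorem B.** We may assume that the cover is connected. For $d\ge4$, a section over the cover lifts the monodromy of its fundamental group to $\mathrm{Mod}(\Sigma,*)$. This contradicts Theorem 5.1.

For $d=1$, the base is the dual projective plane, which is simply connected. A section would give a line subbundle of the tautological rank-two bundle. The total Chern class $1-t+t^2$ would then factor as $(1+at)(1+bt)$ with $a,b\in\mathbb Z$, which is impossible.

For $d=2$, the universal cover of $U_2$ is $\mathrm{SL}_3(\mathbb C)/\mathrm{SO}_3(\mathbb C)$, whose second homotopy group is $\mathbb Z/2$. The pullback of the universal conic is the quotient of $\mathrm{SL}_3(\mathbb C)$ by a Borel subgroup of $\mathrm{SO}_3(\mathbb C)$. Its second homotopy group is $\mathbb Z$. A section would embed $\mathbb Z/2$ in $\mathbb Z$. ∎

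**Proof of Theorem A.** The case $d=3$ was proved in §§2.2–2.3. For any $d$, the points chosen by an $n$-multisection form an $n$-sheeted cover of $U_d$, over which the universal curve has a tautological section. Theorem B therefore excludes $d\neq3$. ∎

**Proof of Corollary D.** A splitting over a finite-index subgroup of $\mathrm{Mod}(\Sigma_3)$ would lift the monodromy of plane quartics on a finite-index subgroup of $\pi_1(U_4)$. This contradicts Theorem 5.1. ∎

## References

- [BC] I. Banerjee and W. Chen, *Choosing points on cubic plane curves: rigidity and flexibility*, arXiv:2101.03824.
- [C] W. Chen, *Obstructions to choosing distinct points on cubic plane curves*, arXiv:1806.10207.
- [CS] L. Chen and N. Salter, *The Birman exact sequence does not virtually split*, Math. Res. Lett. 28 (2021).
- [DL] I. Dolgachev and A. Libgober, *On the fundamental group of the complement to a discriminant variety*, Lecture Notes in Math. 862, Springer, 1981.
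- [EK] C. Earle and I. Kra, *On sections of some holomorphic families of closed Riemann surfaces*, Acta Math. 137 (1976).
- [F] B. Farb, *Rigidity of moduli spaces and algebro-geometric constructions*, arXiv:2302.06369.
- [FM] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.
- [FN] E. Fadell and L. Neuwirth, *Configuration spaces*, Math. Scand. 10 (1962).
- [G] B. J. Gassner, *On braid groups*, Abh. Math. Sem. Univ. Hamburg 25 (1961).
- [K] S. Kerckhoff, *The Nielsen realization problem*, Ann. of Math. 117 (1983).
- [L] M. Lönne, *Fundamental groups of projective discriminant complements*, Duke Math. J. 150 (2009).
- [Ma] Q. Ma, *Rational points on generic marked hypersurfaces*, arXiv:2309.12208.
- [Mc] C. McMullen, *Billiards and Teichmüller curves on Hilbert modular surfaces*, J. Amer. Math. Soc. 16 (2003).
- [S] N. Salter, *On the monodromy group of the family of smooth plane curves*, arXiv:1610.04920.
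- [Y] J. Yao, *Rigidity of multisections to the universal cubic plane curve*, arXiv:2607.14128.
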